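# Rigidity of the spectrum in branching laws and on algebraic homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Π be a unitary representation of a real reductive group obtained by restricting an irreducible representation of a larger reductive group, by tensoring irreducible representations, or as L² of an arbitrary algebraic homogeneous space. We prove that, in terms of infinitesimal characters, the spectral measure of Π is equivalent to Lebesgue measure on a locally finite union of affine subspaces with constant real part. Thus there is no singular continuous spectrum and no continuous family of complementary series. This proves a conjecture of Krötz, Kuit, Opdam and Schlichtkrull. We also decompose the tensor product of any two complementary series of any simple group of real rank one.

## 1. Introduction

### Previous results

Zhang [Z] found finitely many complementary series inside tensor products of spherical complementary series of classical rank one groups. This raises two questions. What is the whole non-tempered spectrum of these products? Does a non-tempered spectrum always appear at isolated real parameters, in any rank and for any branching problem? The second question is tied to Arthur's conjectures through the work of Burger–Li–Sarnak [BLS] and Clozel [C] on restriction, induction and tensor products. Venkatesh [V] treated cases for GL(n).

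For L²(G/H), there is a detailed theory when G/H is real spherical [DKKS]. It rests on the theorem of Krötz, Kuit, Opdam and Schlichtkrull [KKOS] that the discrete series of a unimodular real spherical space have infinitesimal characters in a lattice. In [KKOS, §1] they conjecture discreteness, also for twisted discrete series, for all real algebraic homogeneous spaces. Without sphericity, the general results known to me concern temperedness [BK], the optimal decay exponent [BL] and the asymptotic support [HO]. For restrictions there is Kobayashi's theory of the discretely decomposable case [Ko]. Theorem A below needs no sphericity, admissibility or multiplicity hypothesis.

Tensor products of complementary series were decomposed for SL₂(ℝ) and SL₂(ℂ) by Pukánszky, Repka and Naimark (see [Z]). Martin [M] studied the de Sitter group, and scalar representations of SO₀(n,1) are treated in the physics literature [D, PSS]. For Spin(n,1), [AL] handles products with a unitary principal series factor and leaves two complementary factors for future work. For SU(n,1) and Sp(n,1), [Z] finds one component. Theorem C treats all rank one groups and all M-types.

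### New results

A *real reductive group* G is an open subgroup of the real points of a connected reductive algebraic group. Realize G in SLₙ(ℝ), stable under transpose, with Hilbert–Schmidt norm ‖g‖, Cartan involution θ and Iwasawa decomposition KAN. Let 𝔱 be a Cartan subalgebra of the centralizer of 𝔞 in 𝔨. Put E = (i𝔱⊕𝔞)\*.

The lattice Γ ⊂ E of algebraic characters defines a rational structure. Let W be the complex Weyl group. Fix a rational inner product on E invariant under W and θ, and extend it bilinearly to $E_{\mathbb C}$. An irreducible π has an infinitesimal character $\Lambda_\pi\in E_{\mathbb C}$, defined modulo W.

The direct integral decomposition of a unitary representation Π gives a measure class on Ĝ. Push it to $E_{\mathbb C}/W$ and lift it W-invariantly to $E_{\mathbb C}$. We call the result the *spectral class* of Π. We consider two kinds of representations.

**(I)** $\Pi=\operatorname{Ind}_H^G(\tau\circ\iota)$. Here H ⊂ G is any closed semialgebraic subgroup, ι: H → G′ is a continuous semialgebraic homomorphism to a real reductive group, and τ is any irreducible unitary representation of G′. This includes restrictions (H = G), tensor products (H = G, G′ = G×G), and L²(G/H).

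**(II)** Π = L²(Z), the space of half-densities on the real points Z of a smooth algebraic G-variety. In this case put $\Lambda_\tau=0$.

**Theorem A.** *For Π as in (I) or (II), there is a family 𝒮 of real affine subspaces*
$$S=\Lambda_S+iV_S\subset E_{\mathbb C},\qquad V_S\subset E,\quad \Lambda_S\in (V_S^\perp)_{\mathbb C},$$
*with the following properties.*

1. *The spectral class of Π is that of the sum of the Lebesgue measures on the S ∈ 𝒮 (a point mass if $V_S=0$).*
2. *For each r, only finitely many S satisfy $|\operatorname{Re}\Lambda_S|\le r$.*
3. *The $V_S$ belong to a finite set of rational subspaces. There are an integer d ≥ 1 and rational linear maps $A_1,\dots,A_k$ such that every $\Lambda_S$ lies in $\bigcup_j(A_j\Lambda_\tau+d^{-1}\Gamma)$.*

**Corollary B.**

1. *The real parts $\operatorname{Re}\Lambda_\pi$ of the π weakly contained in Π form a closed discrete set. It lies in a rational lattice if $\operatorname{Re}\Lambda_\tau$ is rational.*
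2. *The infinitesimal characters of the irreducible subrepresentations of Π form a closed discrete set. They are real if $\Lambda_\tau$ is real. Each K-type occurs in only finitely many inequivalent irreducible subrepresentations.*
3. *For every algebraic subgroup H, the discrete series of L²(G/H) have real infinitesimal characters lying in a rational lattice.*

Twisted discrete series are case (I) with G′ a torus. So parts 2 and 3 prove the conjecture of [KKOS].

Theorem A does not determine d or which subspaces occur. In Zhang's problem we determine everything. Let G be connected and simple of real rank one, with finite centre and minimal parabolic P = MAN. Write A = {aₜ}, where aₜ acts on $\mathfrak g_j$ by $e^{jt}$, 𝔫 = 𝔤₁⊕𝔤₂ and 𝔤₁ ≠ 0. Put 2ρ = dim 𝔤₁ + 2 dim 𝔤₂. Let I(σ,α) be the space of smooth functions with
$$f(gma_tn)=e^{-\alpha t}\sigma(m)^{-1}f(g).$$
It is a *complementary series* if 0 < α < ρ and it is irreducible and unitarizable. We use the same notation for unitary completions. Let $\mathcal P_j$ be the M-module of polynomials of weighted degree j on $\mathfrak g_{-1}\oplus\mathfrak g_{-2}$, with weights 1 and 2.

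**Theorem C.** *For any two complementary series,*
$$I(\sigma_1,\alpha)\otimes I(\sigma_2,\beta)\;\cong\;\big(I(\sigma_1,\rho)\otimes I(\sigma_2,\rho)\big)\ \oplus\bigoplus_{0\le j<\rho-\alpha-\beta} I(\sigma_1\otimes\sigma_2\otimes\mathcal P_j,\ \alpha+\beta+j).$$
*Each irreducible M-summand of $\sigma_1\otimes\sigma_2\otimes\mathcal P_j$ contributes one complementary series.*

The first term is the tempered representation $\operatorname{Ind}_{MA}^G(\sigma_1^w\otimes\sigma_2)$, with w the nontrivial Weyl element. Its decomposition is studied in [M, AL]. For spherical factors it is L²(G/MA). In that case I(1,α+β+2i), for α+β+2i < ρ, has multiplicity $\dim\mathcal P_{2i}^M$. This equals 1 for SO₀(n,1), i+1 for SU(n,1), and ⌊i/2⌋+1 for Sp(n,1), where n ≥ 2.

To prove Theorem A, we damp a matrix coefficient by $\|g\|^{-s}$, expand it by the Plancherel formula, and continue to s = 0. Resolution of singularities shows that only hyperplane poles arise, and positivity then locates the spectrum. Combining contour shifts with positivity is an idea from Langlands' theory of Eisenstein series and from work of Heckman and Opdam.

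## 2. Standard facts

Let ℰ be the span of the functions $p(\Lambda)e^{\langle\Lambda,x\rangle}$, with p a polynomial and x ∈ E. Let $C_c^\infty(G)_K$ denote the test functions that are K-finite on both sides.

**(F1)** The map $\hat G\to E_{\mathbb C}/W$ is continuous with finite fibres (see [KKOS, §1]). Unitarity gives $\theta\bar\Lambda_\pi\in W\Lambda_\pi$. Also, $\operatorname{Re}\Lambda_\pi$ is bounded on the set of unitary π containing a given K-type. Indeed, only finitely many discrete series enter their Langlands data, and boundedness of matrix coefficients bounds the real part of the continuous parameter [Kn].

**(F2) Arthur's multiplier theorem** [A, Theorem III.4.2]. For $f\in C_c^\infty(G)_K$ and W-invariant m ∈ ℰ, there is $f_m\in C_c^\infty(G)_K$ with $\pi(f_m)=m(\Lambda_\pi)\pi(f)$ for all π ∈ Ĝ.

**(F3) Harish-Chandra's inversion formula** [HC; Kn, Ch. XIII]. For $h\in C_c^\infty(G)_K$,
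$$h(g)=\sum_{P,\sigma}\int_{i\mathfrak a_P^*}\operatorname{tr}\big(\pi_{\sigma,\nu}(h)\pi_{\sigma,\nu}(g^{-1})\big)\,p_\sigma(\nu)\,d\nu .$$
Here P runs over standard cuspidal parabolics and σ over discrete series of $M_P$. Only finitely many terms are nonzero. In the compact picture, $\pi_{\sigma,\nu}(h)$ is a finite matrix, entire in ν and rapidly decreasing when Re ν is bounded.

The infinitesimal character of $\pi_{\sigma,\nu}$ is $\lambda_\sigma+\nu$, and all $\lambda_\sigma$ lie in one rational lattice. The density $p_\sigma$ is a polynomial times tangents and cotangents of $\frac{\pi}{2}\beta^\vee(\nu)$, for coroots $\beta^\vee\in\mathfrak a_P$. It is regular on $i\mathfrak a_P^*$. So on any tube with bounded real part, it is a holomorphic function of polynomial growth divided by finitely many factors $\beta^\vee(\nu)-k$ with k ∈ ℤ∖{0}.

**(F4) Casselman's subrepresentation theorem** [Kn, Ch. VIII]. Every irreducible (𝔤,K)-module embeds in a minimal principal series. We use it in the following form.

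Write g = κ(g)a(g)n(g). Fix a rational basis $(e_j)$ of 𝔞 and define $q_j$ by $\log a(g)=\sum_j(\log q_j(g))e_j$. The $q_j$ are positive semialgebraic functions, and $q_j^{\pm1}$ is bounded by a power of ‖g‖. For a suitable representative Λ of $\Lambda_\pi$, each K-finite matrix coefficient of π has the form
$$\langle\pi(g^{-1})u,u'\rangle=\int_K U(\kappa(gk),k)\prod_j q_j(gk)^{-(\Lambda+\rho)(e_j)}\,dk. \tag{1}$$
Here ρ is the half sum of the positive restricted roots, and U is a polynomial in the matrix entries on K×K.

Apply the theorem to σ and induce in stages. This gives (1) for $\pi_{\sigma,\nu}$, with $\Lambda=\lambda_\sigma+\nu$ for a suitable representative $\lambda_\sigma$, and with U independent of ν.

## 3. Euler integrals

A *semialgebraic measure space* is a semialgebraic manifold X with a positive semialgebraic density dx. Functions on it need only be defined almost everywhere. Semialgebraic groups with Haar measure are examples. The following is a form of the theorem of Atiyah [At] and Bernstein–Gelfand on complex powers.

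**Lemma 1.** *Let $q_1,\dots,q_r$ be positive semialgebraic functions on X. Let ℛ be a complex algebra generated by finitely many real semialgebraic functions. There is a finite set ℱ of integral linear forms on ℂʳ with the following property.*

*For R ∈ ℛ and B > 0, there are a finite product b(ζ) of factors ℓ(ζ)+k, with ℓ ∈ ℱ and k ∈ ℤ, and a holomorphic function F of polynomial growth on the tube |Re ζ| < B. At each point of this tube where $\int_X R\,q^\zeta dx$ converges absolutely, every factor of b has positive real part and the integral equals F(ζ)/b(ζ).*

*Proof.* Discard a null set so that X is open in some ℝⁿ. Take the joint graph of the $q_j$, the generators of ℛ and the density. Take its Zariski closure in a product of projective lines, and apply Hironaka's theorem to each component.

Up to null sets, X becomes a union of components of the complement of a normal crossing divisor in a compact real analytic manifold. Locally, each given function and the density is either zero or a Laurent monomial times an analytic unit. Choose a finite partition of unity in such charts, with each cutoff χ ≥ 0 positive at the centre of its chart. None of these choices depends on R.

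The integral is now a finite sum of integrals over orthants,
$$\int_{y_i>0}\chi(y)\tilde R(y)\prod_j u_j(y)^{\zeta_j}\prod_i y_i^{\ell_i(\zeta)+k_i}\,dy .$$
The $u_j$ are positive analytic functions, and the $\ell_i$ do not depend on R. We omit zero terms and choose $k_i\in\mathbb Z$ so that the analytic function $\tilde R$ is divisible by no $y_i$. Absolute convergence then forces $\operatorname{Re}\ell_i(\zeta)+k_i+1>0$ for all i.

Integrate by parts J times in each variable. The denominators produced are $\ell_i(\zeta)+k_i+l$ for 1 ≤ l ≤ J. For large J, the remaining integral is holomorphic and of polynomial growth on the tube. Take a common denominator. ∎

**Lemma 2.** *Let Π be as in (I) or (II). There are a semialgebraic measure space X, a semialgebraic map γ: X → G, positive semialgebraic functions $p_1,\dots,p_l$, an algebra ℛ as in Lemma 1, and a vector $\eta\in\mathbb C^l$ given by a rational affine function of $\Lambda_\tau$, with the following property.*

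*There is a family of equivariant maps $C_c^\infty(G)\to\Pi$, $f\mapsto v_f$, whose images span a dense subspace. Each map satisfies*
$$\langle v_{f_1},v_{f_2}\rangle=T(f_2^**f_1),\qquad T(f)=\int_X f(\gamma(x))R(x)p(x)^\eta dx, \tag{2}$$
*for some R ∈ ℛ such that $\int_X\|\gamma\|^{-n}|Rp^\eta|\,dx<\infty$ for large n.*

*Proof.* In case (I), let dh be the geometric mean of left and right Haar measure on H. Let K′ be the maximal compact subgroup of G′. For a K′-finite vector u of τ put
$$v_f(g)=\int_H f(gh)\tau(\iota h)u\,dh.$$
These are the usual generators of the induced representation. Unfolding gives (2) with
$$T(f)=\int_H f(h)\langle\tau(\iota h)u,u\rangle\,dh.$$
Insert (1) for τ and take X = H×K′. The integrability holds because $\|\iota(h)^{\pm1}\|$ is bounded by a power of ‖h‖, and $\|h\|^{-n}$ is integrable on H for large n.

In case (II), cell decomposition identifies Z semialgebraically, up to a null set, with a bounded open subset of a Euclidean space. Polynomials u on this set are dense in L². Put $v_f=\Pi(f)u$. Then
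$$T(f)=\int_{G\times Z}f(g)\,u(z)\overline{u(gz)}\,J(g,z)^{1/2}\,dg\,dz,$$
where the absolute Jacobian J is semialgebraic. Cauchy–Schwarz in z gives the integrability. ∎

## 4. Positivity and contour shifts

Let 𝒜 be a set of hyperplanes {ℓ(Λ) = a} in $E_{\mathbb C}$, with ℓ a real linear form and a ∈ ℂ. Assume that only finitely many of them meet each tube |Re Λ| ≤ r.

A *flat* is a nonempty intersection of members of 𝒜, including $E_{\mathbb C}$ itself. Each flat has a unique expression $Y=\Lambda_Y+(V_Y)_{\mathbb C}$ with $V_Y\subset E$ and $\Lambda_Y\in(V_Y^\perp)_{\mathbb C}$. Put
$$Y^t=\Lambda_Y+iV_Y.$$
Write Y(Λ) for the smallest flat containing Λ, and put Y° = {Λ : Y(Λ) = Y}.

**Proposition 3.** *Let μ be a positive W-invariant measure with all moments finite, supported in*
$$\{\Lambda:\ |\operatorname{Re}\Lambda|\le r_0,\ \ \theta\bar\Lambda\in W\Lambda\}.$$
*Suppose that for each m ∈ ℰ the function*
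$$I_m(s)=\sum_a\int_{x_a+iV_a}\frac{m(\Lambda)F_a(\Lambda,s)}{\prod_jL_{aj}(\Lambda,s)}\,d\Lambda, \tag{3}$$
*defined near some s₀ > 0, extends to an entire function with $I_m(0)=\int m\,d\mu$. The sums and products are finite, the data are independent of m, and we assume:*

- *$x_a\in E$, and $x_a+(V_a)_{\mathbb C}$ is a flat.*
- *For some $B>\max(r_0+2,|x_a|,s_0)$, the function $F_a$ is holomorphic for Λ in this flat with |Re Λ| < B and for |Re s| < B. It decreases rapidly in Λ, locally uniformly in s.*
- *$L_{aj}=\ell_{aj}(\Lambda)+c_{aj}+b_{aj}s$, with $\ell_{aj}$ and $b_{aj}$ real and $\operatorname{Re}L_{aj}(x_a,s_0)>0$. Either $\ell_{aj}=0$, or $\{L_{aj}(\cdot,0)=0\}$ belongs to 𝒜.*

*Then μ is a finite sum of measures on the spaces $Y^t$. Each has a density with respect to Lebesgue measure that is a real analytic function divided by a nonzero polynomial.*

*Proof.* **Step 1: localization at a flat.** Fix a flat Y. Write $V=V_Y$ and $c=\operatorname{Re}\Lambda_Y$, and assume |c| ≤ r₀. Let z(Λ,s) be the product of

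- all $L_{aj}$ for which $L_{aj}(\cdot,0)$ is not identically zero on Y, and
- equations of all members of 𝒜 that meet |Re Λ| ≤ B and do not contain Y.

The polynomial z₀ = z(·,0) has no zero on Y°. We claim that for m ∈ ℰ and 0 < ε ≤ 1,
$$\int m z_0\,d\mu=\sum_b\int_{\Lambda_Y+\varepsilon e_b+iV_b}\frac{m(\Lambda)\Phi_b(\Lambda)}{Q_b(\Lambda-\Lambda_Y)}\,d\Lambda. \tag{4}$$
The sum is finite and its data are independent of m and ε. They satisfy $V\subset V_b\subset E$, $e_b\in V_b\cap V^\perp$ and $|e_b|\le1$. Each $Q_b$ is a product of real linear forms that vanish on V and are positive at $e_b$. Each $\Phi_b$ is holomorphic and rapidly decreasing on the part of $\Lambda_Y+(V_b)_{\mathbb C}$ where |Re Λ| < B.

To prove this, replace m by mz(·,s) in (3). Expanding z in powers of s shows that the result is entire, with value ∫mz₀ dμ at s = 0. Terms whose flat does not contain Y vanish. In the other terms, the surviving denominators have the form
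$$L_j=\ell_j(\Lambda-\Lambda_Y)+b_js,\qquad \ell_j|_V=0\qquad(j\ge1).$$
Regard them as linear forms on $V_a\times\mathbb R$, and put L₀ = s.

Suppose L₀ and the forms occurring in a denominator are linearly dependent. Then one of them, $L_i$, is a combination of later forms that occur. Multiply by the resulting identity $1=\sum_{j>i}a_jL_j/L_i$. In each new term the denominator has the same degree and a lexicographically larger exponent vector, so this process terminates. We are reduced to terms
$$s^{-k}\int_{x_a+iV_a}m(\Lambda)\tilde F(\Lambda,s)\prod_{j\in J}L_j^{-n_j}\,d\Lambda \tag{5}$$
in which the $\ell_j|_{V_a}$, j ∈ J, are linearly independent.

Choose $e\in V_a\cap V^\perp$ with |e| ≤ 1 and $\ell_j(e)>0$ for j ∈ J. The set
$$\{(x,\sigma)\in(x_a+V_a)\times\mathbb R:\ |x|<B,\ |\sigma|<B,\ \ell_j(x-c)+b_j\sigma>0\ \ (j\in J)\}$$
is open and convex, and contains both $(x_a,s_0)$ and (c+εe, 0). Move the contour to $x+iV_a$, keeping (x, Re s) in this set. By Cauchy's theorem, this continues the integral in (5) holomorphically to a strip containing 0 and s₀. Near s = 0 we may use the contour
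$$c+\varepsilon e+iV_a=\Lambda_Y+\varepsilon e+iV_a.$$
Taking the constant Laurent coefficient of each term (5), by differentiation under the integral sign, gives (4).

**Step 2: every Λ₀ ∈ supp μ lies in $Y(\Lambda_0)^t$.** Take Y = Y(Λ₀) and x₀ = Re Λ₀. Then |x₀|² = |c|² + |x₀−c|², so |c| ≤ r₀. Suppose x₀ ≠ c. Choose ε and r with |c|+ε < r < |x₀|.

For W-invariant m ∈ ℰ put $m^*(\Lambda)=\overline{m(\theta\bar\Lambda)}$. This is a W-invariant element of ℰ, and it equals $\bar m$ on supp μ. Choose a polynomial p equal to 1 at Λ₀ and 0 on the rest of WΛ₀. The W-average q of pz₀ satisfies q(Λ₀) ≠ 0. Put
$$\chi_n(\Lambda)=\sum_{w\in W}e^{n\langle w\Lambda,x_0\rangle},\qquad n=0,1,2,\dots$$
Apply (4) to $m=pq^*\chi_n\chi_n^*$. On its contours |Re Λ| ≤ |c|+ε, so
$$\int|q|^2|\chi_n|^2\,d\mu\le Ce^{2n(|c|+\varepsilon)|x_0|}.$$
Hence $\sum_ne^{-2nr|x_0|}|\chi_n(\Lambda)|^2<\infty$ for μ-almost every Λ with q(Λ) ≠ 0. On the other hand,
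$$\sum_n\chi_n(\Lambda)\zeta^n=\sum_w\big(1-\zeta e^{\langle w\Lambda,x_0\rangle}\big)^{-1},$$
and the poles on the right cannot cancel. Comparing radii of convergence gives ⟨Re Λ, x₀⟩ ≤ r|x₀| for almost every such Λ. This inequality fails throughout a neighbourhood of Λ₀, contradicting Λ₀ ∈ supp μ.

**Step 3: the density on $Y^t$.** Fix Y as in Step 1. Write $\Lambda=\Lambda_Y+u+\xi$ with $u\in(V^\perp)_{\mathbb C}$ and $\xi\in V_{\mathbb C}$. For t ≥ 1 put
$$g_t(u)=e^{t(\langle u,u\rangle+2\langle c,u\rangle)},\qquad\text{so that}\qquad |g_t(u)|=e^{t(|c+\operatorname{Re}u|^2-|c|^2-|\operatorname{Im}u|^2)}.$$
For y ∈ V, formula (4) also holds for $m=g_t(u)e^{\langle\xi,y\rangle}$. Indeed, this m is an integral of exponentials $e^{\langle\Lambda,x\rangle}$ against a measure with Gaussian decay. Fubini's theorem applies because all real parts are bounded.

Let Λ ∈ supp μ with z₀(Λ) ≠ 0. Then Y(Λ) ⊃ Y. By Step 2, Re Λ is the point of least norm in Re Y(Λ), which contains c+V. Therefore ξ ∈ iV, and either Re Λ = c or |Re Λ| < |c|. It follows that $|g_t(u)|\le1$, and that $g_t(u)\to0$ unless u = 0. As t → ∞, the left side of (4) therefore tends to
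$$\psi(y)=\int_{Y^t}e^{\langle\xi,y\rangle}z_0\,d\mu.$$

On the right side take ε = 1/t, and let n bound the degrees of the $Q_b$. On the contour $u=e_b/t+iv$, with $v\in V_b\cap V^\perp$, we have
$$|g_t(u)|\le Ce^{-t|v|^2},\qquad |Q_b(u)|^{-1}\le Ct^n.$$
Expand $\Phi_b(\Lambda_Y+u+\xi)$ in u through degree 2n. Its Taylor coefficients $\Phi_{b,\beta}(\xi)$ are analytic and rapidly decreasing on iV. By Cauchy's estimates, the remainder is $O(|u|^{2n+1}(1+|\xi|)^{-k})$ for every k. Its contribution to (4) is at most
$$Ct^n\int(t^{-1}+|v|)^{2n+1}e^{-t|v|^2}dv=O(t^{-1/2}).$$

The Taylor terms contribute a linear combination, with coefficients depending only on t, of the finitely many functions
$$y\mapsto\int_{iV}e^{\langle\xi,y\rangle}\Phi_{b,\beta}(\xi)\,d\xi.$$
A finite-dimensional space of functions is closed under pointwise limits, so ψ is also such a combination. By uniqueness of Fourier transforms, $z_0\,\mu|_{Y^t}=\Phi(\xi)\,d\xi$ with Φ analytic.

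Thus μ has density Φ/z₀ on $Y^t\cap Y^\circ$, a set of full Lebesgue measure in $Y^t$. By Step 2, these finitely many disjoint sets cover supp μ. ∎

## 5. Proof of Theorem A and Corollary B

**The arrangement.** Take the data of Lemma 2. Apply Lemma 1 on X×K to the positive functions
$$q_j(\gamma(x)k),\qquad p_i(x),\qquad \|\gamma(x)\|,$$
and to the algebra generated by ℛ and the entries of κ(γ(x)k) and k. This gives a finite set ℱ. Put
$$\zeta(\Lambda,s)=\big((-(\Lambda+\rho)(e_j))_j,\ \eta,\ -s\big).$$
Let 𝒜 consist of all W-translates of the following hyperplanes, for k ∈ ℤ:

- ℓ(ζ(Λ,0)) = k, for those ℓ ∈ ℱ for which the left side is nonconstant;
- $\beta^\vee(\Lambda)=k$, for the coroots $\beta^\vee$;
- ℓ(Λ) = k, for a finite set of rational forms ℓ that are integral on all $\lambda_\sigma$ and include defining equations for every $\mathfrak a_P^*$.

Each of these has the form
$$\ell(\Lambda)=\ell'(\Lambda_\tau)+k/d_0, \tag{6}$$
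with k ∈ ℤ, d₀ fixed, and (ℓ,ℓ′) in a finite set of pairs of rational forms. In particular, only finitely many meet each tube. Every $\lambda_\sigma+\mathfrak a_{P,\mathbb C}^*$ is a flat.

**The spectral measure of a vector.** Take one of the maps in Lemma 2, and let $f=f_1*f_2$ with $f_1,f_2\in C_c^\infty(G)_K$. The vectors $v=v_f=\Pi(f_1)v_{f_2}$ are smooth and K-finite. As the map and f vary, they span a dense subspace.

Let μ be the spectral measure of v, lifted W-invariantly to $E_{\mathbb C}$. By (F1) it has the support required in Proposition 3. Its moments are finite because v is smooth and $\mathbb C[E_{\mathbb C}]$ is integral over its W-invariants.

Given m ∈ ℰ, let m′ be its W-average. Put
$$h=f^**f,\qquad h'=f^**(f_1)_{m'}*f_2.$$
By (F2) and (2), $\pi(h')=m'(\Lambda_\pi)\pi(h)$ and $\int m\,d\mu=T(h')$. Since h′ has compact support,
$$I_m(s)=T(\|\cdot\|^{-s}h')$$
is entire, with $I_m(0)=\int m\,d\mu$. For large Re s, the measure $\|\cdot\|^{-s}T$ is finite. So (F3) and Fubini's theorem give
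$$I_m(s)=\sum_{P,\sigma}\int_{i\mathfrak a_P^*}m'(\lambda_\sigma+\nu)\;T\Big(g\mapsto\|g\|^{-s}\operatorname{tr}\big(\pi_{\sigma,\nu}(h)\pi_{\sigma,\nu}(g^{-1})\big)\Big)\,p_\sigma(\nu)\,d\nu .$$

Expand the trace in a K-finite basis and insert (1). The factor T(…) becomes a finite sum. Each term is an entry of $\pi_{\sigma,\nu}(h)$ times an integral over X×K as in Lemma 1, with exponent $\zeta(\lambda_\sigma+\nu,s)$.

Choose s₀ so large that all these integrals converge absolutely for imaginary ν and Re s > s₀−1. Then choose B as in Proposition 3, and apply Lemma 1 on a sufficiently large tube. The resulting denominators have positive real part at $(\lambda_\sigma,s_0)$. The denominators of $p_\sigma$ have this property after a choice of signs, because k ≠ 0 in (F3). The numerators decrease rapidly because $\pi_{\sigma,\nu}(h)$ does.

Writing out the average m′ and changing variables by W gives an expression (3) satisfying all the hypotheses of Proposition 3.

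**Conclusion.** A real analytic function on $Y^t$ is either identically zero or nonzero almost everywhere. Hence μ is equivalent to the sum of the Lebesgue measures on finitely many $Y^t$. The arrangement 𝒜 does not depend on v. Choose countably many v spanning a dense subspace, and let 𝒮 consist of all $Y^t$ that occur. This proves parts 1 and 2 of Theorem A.

The point $\Lambda_Y$ is the unique solution in $(V_Y^\perp)_{\mathbb C}$ of a system of independent equations (6). There are finitely many possible coefficient matrices, and they are rational, as is the inner product. This proves part 3. ∎

For Corollary B, note that ⋃𝒮 is closed. By (F1) it contains $\Lambda_\pi$ for every π in the support of Π, and the real part is constant on each S. This gives part 1. An irreducible subrepresentation gives an atom of the spectral class, hence a zero-dimensional S. Parts 2 and 3 now follow from Theorem A and from the boundedness and finiteness statements in (F1). ∎

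## 6. Proof of Theorem C

The discrete part will come from jets along the diagonal, an idea used by Neretin–Olshanski and in [Z]. The new step is to identify the whole orthogonal complement.

### Preliminaries

Put I₁ = I(σ₁,α) and I₂ = I(σ₂,β). Denote their completions by (π₁,ℋ₁) and (π₂,ℋ₂), and let ℋ = ℋ₁⊗ℋ₂. Write $\delta_r$ for the dilations and |·| for a homogeneous norm, on both N and N̄. The homogeneous dimension is 2ρ.

On $C_c^\infty(\bar N)$, the invariant inner product of a complementary series I(σ,α) is given by a Knapp–Stein kernel Ω(y⁻¹x). The distribution Ω is smooth away from e and homogeneous of degree −2ρ−2(ρ−α). The dual norm, on I(σ,2ρ−α), has a kernel Ω′ that is smooth away from e and homogeneous of degree −2α. These properties follow from invariance and the double transitivity of G on G/P.

Since Ω′ is locally integrable, the dual norm is dominated by the L²(K) norm. By duality, ℋ₁ and ℋ₂ embed continuously in vector-valued L²(K).

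Let 𝒱 ⊂ ℋ be the space of smooth sections Φ on G/P×G/P. The formula F(g)(g′) = Φ(gg′,g) identifies 𝒱 with the smooth induction from P to G of $I_1\otimes\sigma_2e^\beta$. For a P-stable subspace U ⊂ I₁, write Ind(U) ⊂ 𝒱 for the corresponding induced space. We use two kinds of subspaces.

First, let $I_1^j$ consist of the functions whose Taylor series on N̄ at e has no terms of weighted degree below j. On N̄ we have $\pi_1(a_t)f=e^{\alpha t}f\circ\delta_{e^t}$. Since 𝔫 raises A-weights, the filtration is P-stable. With $\mathcal V^j=\operatorname{Ind}(I_1^j)$,
$$\mathcal V^j/\mathcal V^{j+1}\cong I(\sigma_1\otimes\sigma_2\otimes\mathcal P_j,\ \alpha+\beta+j). \tag{7}$$

Second, use the chart n ↦ nwP. The σ₁-valued Schwartz functions on N embed continuously in I₁, as sections flat at eP. In this chart N acts by left translations, and $\pi_1(a_t)f=e^{-\alpha t}f\circ\delta_{e^{-t}}$. Let $\mathscr S_0$ be the P-stable space of those Schwartz functions whose moments all vanish. Its annihilator among tempered distributions consists of the polynomials. Put $\mathcal D=\operatorname{Ind}(\mathscr S_0)$, and let ℋ₀ be its closure in ℋ.

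### Step 1: ℋ₀ is equivalent to ℋ′ = I(σ₁,ρ)⊗I(σ₂,ρ)

Let Δ be the positive left-invariant, M-invariant sub-Laplacian on N. Its real powers are automorphisms of $\mathscr S_0$. To recall why, note that the heat kernel $h_t$ is Schwartz [FS]. For $f\in\mathscr S_0$, subtracting Taylor polynomials of $h_t$ shows that every Schwartz seminorm of $f*h_t$ is $O(t^{-k})$ as t → ∞, for all k. So for an integer k > max(z,0),
$$\Delta^zf=\Gamma(k-z)^{-1}\int_0^\infty t^{k-z-1}(\Delta^kf)*h_t\,dt$$
converges in $\mathscr S_0$ and is continuous in f.

In the P-module inducing 𝒟, the element aₜ acts by $f\mapsto e^{(\beta-\alpha)t}f\circ\delta_{e^{-t}}$. Hence $\mathcal B=\Delta^{(\beta-\alpha)/2}$ induces a G-isomorphism from 𝒟 onto the analogous space 𝒟′ for the parameters (ρ,ρ). The space 𝒟′ is dense in ℋ′, because $\mathscr S_0$ is dense in L²(N).

Let (F,F′) lie in the closure of the graph of this isomorphism in ℋ₀⊕ℋ′. We have a continuous inclusion ℋ ⊂ L²(K;ℋ₁⊗σ₂). Passing to a subsequence that converges almost everywhere on K gives, for almost every k,
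$$\int_N\langle F'(k),\varphi\rangle=\int_N\langle F(k),\mathcal B\varphi\rangle\qquad\text{for all }\varphi\in\mathscr S_0\otimes\sigma_2.$$
So if one of F(k), F′(k) vanishes, the other is a polynomial.

Neither L²(N) nor ℋ₁ contains a nonzero polynomial. For ℋ₁, its translates would span a finite-dimensional unipotent N-module. That would give an N-fixed vector, contradicting the Howe–Moore theorem.

Both projections of the closed graph are therefore injective bounded intertwiners with dense range. Polar decomposition gives ℋ₀ ≅ ℋ′.

### Step 2: a scaling estimate

Let F range over a bounded subset of 𝒱, and define Fₜ(k) = π₁(aₜ)F(k) for k ∈ K. We claim that
$$\|F_t\|_{\mathcal H}\le Ce^{(\rho-\beta)t}\qquad(t\ge0). \tag{8}$$

As an ℋ₁-valued element of I₂, the vector Fₜ is f(k) = π₁(kaₜ)F(k). For X ∈ 𝔤₋₁, viewed as a left-invariant vector field on N̄, the derivative κ⁻¹Xκ lies in
$$\mathfrak k\cap(\mathfrak g_{-1}+\operatorname{Lie}P)\subset\mathfrak g_{-1}+\mathfrak g_0+\mathfrak g_1.$$
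On the latter space Ad(a₋ₜ) has norm eᵗ. Use a partition of unity and translate by K, so that f is supported in a fixed compact subset of N̄. Since π₁ is unitary, we obtain
$$\|X_1\cdots X_jf(x)\|\le C_je^{jt}\qquad(X_i\in\mathfrak g_{-1}).$$

The squared norm of f is the pairing of the kernel Ω of I₂ with the matrix-valued function $\Theta(x)=\int\langle f(yx),f(y)\rangle_{\mathcal H_1}dy$. This function satisfies the same derivative bounds. Split the pairing by a smooth cutoff at |x| ≈ e⁻ᵗ.

Since 𝔤₋₁ generates the Lie algebra of N̄, the functions $\Theta\circ\delta_{e^{-t}}$ are bounded in $C^\infty$. By homogeneity, the inner part is $O(e^{2(\rho-\beta)t})$. The outer part is at most
$$C\int_{|x|\ge e^{-t}}|x|^{-2\rho-2(\rho-\beta)}dx=O(e^{2(\rho-\beta)t}).$$
This proves (8).

Now let n be the least nonnegative integer with n ≥ ρ−α−β.

### Step 3: 𝒱ⁿ ⊂ ℋ₀

Let F ∈ 𝒱ⁿ. Choose an M-invariant $\chi\in C_c^\infty(\bar N)$ equal to 1 near e, and put $F^{(t)}(k)=(\chi\circ\delta_{e^t})F(k)$. By Taylor's formula, the functions
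$$k\mapsto e^{(\alpha+n)t}\pi_1(a_{-t})F^{(t)}(k)$$
are bounded in 𝒱. By (8), $\|F^{(t)}\|\le Ce^{(\rho-\alpha-\beta-n)t}\le C$. Also $F^{(t)}\to0$ in L²(K×K), so $F^{(t)}\to0$ weakly in ℋ.

The space ℋ₀ is weakly closed, so it suffices to treat $F-F^{(t)}$. We may thus assume that all F(k) are supported in one compact subset of N.

Choose an M-invariant Schwartz function Ψ on N whose Euclidean Fourier transform, in exponential coordinates, equals 1 near 0. Put $\Psi_t=e^{-2\rho t}\Psi\circ\delta_{e^{-t}}$. Convolution with Ψₜ preserves all moments, so $F-F*\Psi_t\in\mathcal D$. The functions
$$e^{(2\rho-\alpha)t}\big(\pi_1(a_{-t})(F(k)*\Psi_t)\big)(x)=\int_NF(k)(y)\,\Psi\big((\delta_{e^{-t}}y)^{-1}x\big)\,dy$$
are bounded in Schwartz space, together with their derivatives in k. By (8),
$$\|F*\Psi_t\|\le Ce^{(\alpha-\beta-\rho)t}\longrightarrow0.$$
Hence F ∈ ℋ₀.

### Step 4: 𝒱 ∩ ℋ₀ ⊂ 𝒱ⁿ

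Let D be a real left-invariant differential operator on N̄, homogeneous of degree j < n. Let $\phi\in C_c^\infty(\bar N;\sigma_1\otimes\sigma_2)$. Consider the functional
$$\Phi\longmapsto\int_{\bar N}\big\langle D_x\Phi(yx,y)|_{x=e},\ \phi(y)\big\rangle\,dy. \tag{9}$$
These functionals vanish on 𝒟, and their common kernel in 𝒱 is 𝒱ⁿ. It suffices to show that they are bounded for the norm of ℋ.

The functional (9) is the limit as ε → 0 of the pairings with
$$u_\varepsilon(x,y)=\phi(y)\,\omega_\varepsilon(y^{-1}x).$$
Here $\omega_\varepsilon=\varepsilon^{-2\rho-j}\omega\circ\delta_{1/\varepsilon}$ is the transpose of D applied to a real, compactly supported approximate identity. Let Ω′₁ be the dual kernel for I₁. Uniformly in ε,
$$\Big|\iint\Omega_1'(x'^{-1}zx)\,\omega_\varepsilon(x)\omega_\varepsilon(x')\,dx\,dx'\Big|\le C|z|^{-2\alpha-2j}.$$
For |z| ≥ C′ε this follows by moving the derivatives onto Ω′₁. For |z| ≤ C′ε, scaling gives the bound $C\varepsilon^{-2\alpha-2j}$, which suffices.

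The squared dual norm of $u_\varepsilon$ is therefore at most
$$C\iint|\phi(y)|\,|\phi(y')|\,|y'^{-1}y|^{-2(\alpha+\beta+j)}\,dy\,dy'.$$
This is finite because α+β+j < ρ. So (9) is bounded.

### Conclusion

By Steps 3 and 4, 𝒱/𝒱ⁿ embeds densely in ℋ/ℋ₀. Its K-multiplicities are finite, so the two spaces have the same K-finite vectors. This (𝔤,K)-module is unitary and of finite length, hence semisimple. It is therefore the direct sum of the modules (7) for 0 ≤ j < n.

For irreducible σ and s < ρ, the Langlands classification shows that I(σ,s) has a unique irreducible submodule. If I(σ,s) is semisimple, it is thus irreducible. So each irreducible M-summand in (7) gives a complementary series. Together with Step 1, this proves Theorem C. ∎
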